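\documentclass[11pt]{amsart}
\usepackage[left=3cm,tmargin=3cm,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F}
\newcommand{\N}{\mathrm N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\bF}{\mathbf F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\dist}{\operatorname{dist}}
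\newcommand{\leg}[2]{\bigl(\tfrac{#1}{#2}\bigr)}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Hyperbolic primes and norms from quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an irreducible quadratic polynomial, or a pair of linear polynomials. We prove a local--global principle, valid for all but finitely many quadratic fields $K$, for the existence of infinitely many primes at which the values are norms of integers of $K$. As an application, for all but finitely many Heegner points $z$ of fundamental discriminant, the numbers $\cosh\dist(z,\gamma z)$ with $\gamma\in SL_2(\Z)$ include infinitely many primes. This is an unconditional counterpart of a theorem which Friedlander and Iwaniec obtained at $z=i$ under a hypothesis of Elliott--Halberstam type.
\end{abstract}

\maketitle
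\tableofcontents

\section{Introduction.}
Finding integer points with a prime coordinate on an affine quadric surface is a basic problem of sieve theory. The usual approach needs the distribution of the primes up to $X$ to moduli almost as large as $X$. In this paper we obtain such points without that information, by treating many surfaces at the same time.

\subsection{Main result.}
By a \emph{quadratic system} we mean a tuple $\bF=(F_1,\dots,F_k)$ of irreducible polynomials in $\Q[t]$ with positive leading coefficients, whose product has degree $2$ and two distinct non-zero roots. Thus either $k=1$ and $F_1$ is quadratic, or $k=2$ and $F_1,F_2$ are linear.

Let $K$ be a real or imaginary quadratic field, with ring of integers $\cO_K$ and norm $\N$. Let $\fb_1,\dots,\fb_k$ be fractional ideals of norm one; the main case is $\fb_i=\cO_K$. We study the equations
\begin{equation}\label{eq:main}
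 \N(\alpha_i)=F_i(p),\qquad \alpha_i\in\fb_i\quad(1\le i\le k),\qquad p\text{ prime}.
\end{equation}
Denote by $\pi_{K,\fb}(X)$ the number of primes $p\le X$ for which they are soluble. Call $K$ \emph{admissible} if for every prime $\ell$ there is $t\in\Z_\ell^\times$ such that each $F_i(t)$ is a non-zero element of $\N(\cO_K\otimes\Z_\ell)$. This is necessary for $\pi_{K,\fb}$ to be unbounded.

\begin{theorem}\label{th:main}
Let $\bF$ be a quadratic system. For all but finitely many admissible quadratic fields $K$, and all fractional ideals $\fb_1,\dots,\fb_k$ of norm one, the equations~\eqref{eq:main} are soluble for infinitely many primes $p$. More precisely,
\begin{equation}\label{eq:limsup}
 \limsup_{X\to\infty}\ \pi_{K,\fb}(X)\,\frac{(\log X)^{k+1}}{X}>0 .
\end{equation}
\end{theorem}

\begin{remark}
In this generality the exceptions cannot be dispensed with. Remark~\ref{rem:example} gives a system and an admissible field for which~\eqref{eq:main} has no solution.
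\end{remark}

\begin{remark}
The proof bounds the number of exceptional fields in terms of $\bF$ (Theorem~\ref{th:precise}), but it does not bound their discriminants. In this respect the statement resembles Heath-Brown's theorem~\cite{HB} that all primes, with at most two exceptions, are primitive roots infinitely often.
\end{remark}

\subsection{Primes and norms.}\label{sec:known}
We recall what is known about~\eqref{eq:main} and its linear analogue.
\begin{itemize}
\item[(A)] \emph{One linear polynomial.} Linnik's dispersion method~\cite{Li} yields infinitely many primes $x^2+y^2+1$. Iwaniec~\cite{Iw} treated shifted binary quadratic forms in general by the half-dimensional sieve; see also~\cite{FHRSS}. An asymptotic formula for the number of primes $x^2+y^2+1$ is given in a recent preprint of Jiang, Lau and L\"u~\cite{JLL}. Here the number to be represented has size $p$, and the relevant moduli go up to $p^{1/2}$.

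\item[(B)] \emph{Two linear polynomials.} Friedlander and Iwaniec~\cite{FI} asked for primes
\[
 p=2\cosh\dist(i,\gamma i)=a^2+b^2+c^2+d^2,\qquad \gamma=\mat abcd\in SL_2(\Z),
\]
where $\dist$ is the hyperbolic distance. This amounts to asking that $p-2$ and $p+2$ both be sums of two squares. They proved that the number of such $\gamma$ with $p\le X$ has order $X/\log X$. Their lower bound assumes that the primes have a level of distribution close enough to $1$, and without a hypothesis even the infinitude is open. Unconditional results with squarefree numbers and almost primes in place of primes are due to Sedunova~\cite{Se}.

\item[(C)] \emph{An irreducible quadratic polynomial.} Now~\eqref{eq:main} asks for a prime coordinate on an affine quadric surface. The affine sieve of Bourgain, Gamburd and Sarnak~\cite{BGS} produces almost primes on such surfaces; see Liu and Sarnak~\cite{LS}.
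\end{itemize}
In Cases (B) and (C) the product of the numbers to be represented has size $p^2$. Moduli up to $p$ then appear, far beyond the range of the Generalized Riemann Hypothesis. Theorem~\ref{th:main} covers these two cases.

\subsection{An application of Theorem~\ref{th:main}.}
A point $z$ of the upper half-plane is a \emph{Heegner point} of the imaginary quadratic field $K$ if $\Z z+\Z$ is a fractional ideal of $\cO_K$.

\begin{theorem}\label{th:appl}
The following hold for all but finitely many quadratic fields $K$.
\begin{itemize}
\item[(i)] If $K$ is imaginary and $z$ is any Heegner point of $K$, then infinitely many primes have the form $\cosh\dist(z,\gamma z)$ with $\gamma\in SL_2(\Z)$.
\item[(ii)] There are infinitely many primes $p$ such that $p-2$ and $p+2$ both lie in $\N(\cO_K)$, if and only if the discriminant of $K$ is not divisible by $8$.
\item[(iii)] There are infinitely many primes $p$ such that $(p^2+1)/2\in\N(\cO_K)$.
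\end{itemize}
\end{theorem}

\begin{remark}
We know of no earlier unconditional proof of (i) for any $z$. However, we do not settle the original question of~\cite{FI}, which is (ii) for $K=\Q(i)$: this field might be one of the exceptions. Also, the lower bound~\eqref{eq:limsup} is smaller than the expected order by a power of $\log X$.
\end{remark}

\subsection{Outline of the proof of Theorem~\ref{th:main}.}
Take $r$ fields $K_1,\dots,K_r$, with characters $\chi_1,\dots,\chi_r$, and put $\Xi=\chi_1+\dots+\chi_r$. We restrict $p$ to a progression adapted to all of them. We then sieve, so that $\prod F_i(p)$ is a constant times an integer $G$ with boundedly many prime factors. If $G$ is the norm of an ideal in none of the fields, then $\sum_{d\mid G}\Xi(d)=0$. The obvious divisors of $G$ contribute $r$ each, so some other divisor has $|\Xi(d)|\gg r$.

On the other hand, $\Xi(d)^2$ has mean $O(r)$ over those other divisors. Only an upper bound is needed here, so the primality of $p$ can be replaced by a sieve condition. What remains is a divisor sum along a quadratic polynomial. We control it by Kloosterman sums, as Estermann~\cite{Es} did in the reducible case and Hooley~\cite{Ho} in the irreducible case. The essential point is that the constant in $O(r)$ depends neither on the fields nor on the progression.

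The use of many discriminants to represent one integer also occurs in work on sums of two squarefull numbers, see~\cite{BG}. To pass from a genus to a class we insert auxiliary prime factors, an idea which goes back to Bredikhin and Linnik~\cite{BL}.

\subsection{Notation and convention.}
Write $F_i=\lambda_iP_i$ with $P_i\in\Z[t]$ and $\lambda_i\in\Q_{>0}$, and put
\[
 P(t)=\prod_iP_i(t)=at^2+bt+c,\qquad \Delta=b^2-4ac,\qquad E=\Q(\sqrt\Delta).
\]
The letters $p,q,\ell$ denote primes. Let $\Sigma$ be the set of primes dividing $210\,ac\Delta$, or the numerator or denominator of some $\lambda_i$. If $\ell\notin\Sigma$, then $\ell\ge11$, and $P$ has $\rho(\ell)=1+\leg\Delta\ell$ roots modulo $\ell$, all simple and non-zero. Mertens' theorem in progressions gives
\begin{equation}\label{eq:mertens}
 \sum_{\ell<w,\ \ell\notin\Sigma}\frac{\rho(\ell)}{\ell}=k\log\log w+O(1)\qquad(w\ge3).
\end{equation}
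A field $K_j$ has discriminant $D_j$ and Dirichlet character $\chi_j$. We write $D_j^\flat$ for the product of the prime factors of $D_j$ outside $\Sigma$.

\emph{Implied constants depend at most on $\bF$, unless a subscript indicates otherwise.} The parameter $X$ is large in terms of all other data.

\subsection{Structure of the paper.}
Theorem~\ref{th:appl} is deduced in \S\ref{sec:appl}. The progression is constructed in \S\ref{sec:class}. In \S\ref{sec:box} we parametrize divisors by unimodular matrices and count these in residue classes. This leads to the mean square estimate of \S\ref{sec:sieve}. The proof of Theorem~\ref{th:main} is completed in \S\ref{sec:proof}.

\section{Proof of Theorem~\ref{th:appl}.}\label{sec:appl}

\subsection{Heegner points.}
Take $\bF=\bigl(\frac{t+1}2,\frac{t-1}2\bigr)$. At the unit $t=1+2\ell^4$ the two values are $1+\ell^4$ and $\ell^4$, which are squares in $\Z_\ell$. Hence every field is admissible.

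Let $z$ be a Heegner point of $K$ and put $\fa=\Z z+\Z$. We apply Theorem~\ref{th:main} with $\fb_1=\cO_K$ and $\fb_2=\fa\bar\fa^{-1}$. Outside finitely many $K$, there are infinitely many primes $p$ with
\[
 |\alpha|^2=\frac{p+1}2,\qquad|\beta|^2=\frac{p-1}2,\qquad\alpha\in\cO_K,\quad\beta\in\fa\bar\fa^{-1}.
\]
The real linear map $L(u)=\alpha u+\beta\bar u$ of $\mathbb C$ sends $\fa$ into itself and has determinant $|\alpha|^2-|\beta|^2=1$. Its matrix in the basis $(z,1)$ gives $\gamma\in SL_2(\Z)$ with $\gamma z=L(z)/L(1)$ and $\operatorname{Im}\gamma z=\operatorname{Im}z/|L(1)|^2$. Since $zL(1)-L(z)=\beta(z-\bar z)$, we find
\[
 \cosh\dist(z,\gamma z)=1+\frac{|z-\gamma z|^2}{2\operatorname{Im}z\,\operatorname{Im}\gamma z}=1+2|\beta|^2=p.
\]
This proves (i).

\subsection{The other two systems.}
For (ii) take $\bF=(t-2,t+2)$. If $\ell$ is odd, both values are squares at $t=2+\ell^2$. Next, $5$ is a norm from $\cO_K\otimes\Z_2$ exactly when $8$ does not divide the discriminant. In that case $t=3$ shows that $K$ is admissible. In the other case there is no solution with $p$ odd, because $(p+2)/(p-2)\equiv5\pmod 8$.

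For (iii) take $F_1=(t^2+1)/2$. Every field is admissible, since $F_1(1)=1$. \qed

\section{From ideals to elements.}\label{sec:class}

\begin{definition}
Admissible fields $K_1,\dots,K_r$ form a \emph{coherent family} if the algebras $K_j\otimes\Q_\ell$ are isomorphic to one another for each $\ell\in\Sigma$, and $D_1^\flat,\dots,D_r^\flat$ are independent in $\Q^\times/\Q^{\times2}$.
\end{definition}

\begin{proposition}\label{prop:class}
Let $K_1,\dots,K_r$ be a coherent family, and let $\fb_{1,j},\dots,\fb_{k,j}$ be fractional ideals of $K_j$ of norm one. There are an integer $Q$, divisible by every $D_j$ and by every prime of $\Sigma$, and an integer $t_0$ prime to $Q$, with the following properties. Let $t\equiv t_0\pmod Q$ be large, let $G_i(t)$ be the largest divisor of $P_i(t)$ prime to $Q$, and put $G(t)=\prod_iG_i(t)$. Then:
\begin{itemize}
\item[(i)] $\chi_j(G_i(t))=1$ for all $i,j$;
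\item[(ii)] if $G(t)$ is the norm of an integral ideal of $K_j$, then each $F_i(t)$ is the norm of an element of $\fb_{i,j}$.
\end{itemize}
\end{proposition}

When $k=2$ the integers $G_1(t)$ and $G_2(t)$ are coprime, since a common prime factor of $P_1(t)$ and $P_2(t)$ divides $\Delta$. The rest of this section is the proof of the proposition.

\subsection{Local choices.}\label{sec:local}
We shall use the following fact. If $q\ge11$, if $\theta_1\ne\theta_2$ lie in $\Fp_q$, and if $\epsilon_1,\epsilon_2$ are signs, then
\begin{equation}\label{eq:legendre}
 \leg{t-\theta_1}q=\epsilon_1\quad\text{and}\quad\leg{t-\theta_2}q=\epsilon_2\qquad\text{for some }t\in\Fp_q^\times.
\end{equation}
Indeed the sum of $\prod_{i=1}^2\bigl(1+\epsilon_i\leg{t-\theta_i}q\bigr)$ over $t\in\Fp_q$ equals $q-\epsilon_1\epsilon_2\ge10$, and the points $0,\theta_1,\theta_2$ contribute at most $8$.

Let $\cC_j$ be the narrow class group of $K_j$. Let $H_j$ be the set of classes containing infinitely many prime ideals of degree one whose norm splits completely in $E$. By Chebotarev's theorem $H_j=\cC_j$, unless $EK_j/K_j$ is quadratic and unramified at all finite places. In that case $H_j$ is the corresponding subgroup of index two.

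We choose $t_\ell\in\Z_\ell^\times$ for the primes of three finite sets.
\begin{itemize}
\item[(a)] For $\ell\in\Sigma$, take $t_\ell$ as in the definition of admissibility for $K_1$.
\item[(b)] For $\ell\mid D_1^\flat\cdots D_r^\flat$, take $t_\ell$ such that every $F_i(t_\ell)$ is a non-zero square modulo $\ell$. If $\rho(\ell)=2$ this is possible by~\eqref{eq:legendre}. If $\rho(\ell)=0$ it is possible because $\sum_{t\in\Fp_\ell}\leg{F_1(t)}\ell=\pm1$.
\item[(c)] For each $i$, each $j$ and each class in $H_j$, pick a prime ideal $\fl$ in that class whose norm is a prime $\ell$ that splits completely in $E$. We take these \emph{auxiliary primes} $\ell$ distinct from each other and from the primes in (a) and (b). Choose $t_\ell$ with $\ell^2\,\|\,F_i(t_\ell)$. If $k=2$, the other polynomial takes a unit value at $t_\ell$.
\end{itemize}
Let $\Sigma'$ be the set of all these primes. For every $\ell\in\Sigma'$ and all $i,j$, the number $F_i(t_\ell)$ is a non-zero norm from $\cO_{K_j}\otimes\Z_\ell$. Hence
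\[
 A_i:=\prod_{\ell\in\Sigma'}\ell^{v_\ell(F_i(t_\ell))}
\]
is the norm of an integral ideal $\fa_{i,j}$ of $K_j$. We choose $\fa_{i,j}$ with component $(\ell)$ at every auxiliary prime $\ell\mid A_i$.

\subsection{A quartic character.}\label{sec:quartic}
Write $\cC_j^2$ and $H_j^2$ for the subgroups of squares. The index $[\cC_j^2:H_j^2]$ is $1$ or $2$. Call $j$ \emph{obstructed} if it is $2$; this forces $k=1$. For such $j$ the choices in (b) have to be refined.

Let $j$ be obstructed. Choose a character $\psi_j$ of $\cC_j$ whose restriction to $\cC_j^2$ has kernel $H_j^2$. Then $\psi_j^2$ has kernel $H_j$. So the class field $M$ of $\psi_j$ is cyclic quartic over $K_j$ and contains $EK_j$. Conjugation inverts $\cC_j$, and the inertia group of a prime dividing $D_j$ is a complement to $\Gal(M/K_j)$. Therefore $\Gal(M/\Q)$ is dihedral of order $8$. Its centre is $\Gal(M/EK_j)$, and $\Gal(M/E)$ is a four-group.

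Let $\eta_j$ be a character of $\Gal(M/E)$ which is non-trivial on the centre. We view it as a quadratic id\`ele class character of $E$. It is unramified at the finite places not dividing $D_j$. If $\ell$ splits completely in $EK_j$, its Frobenius is central. Hence
\begin{equation}\label{eq:frob}
 \psi_j(\fl)=\eta_j(\mathfrak l')\in\{\pm1\}\qquad\text{for all primes $\fl$ of $K_j$ and $\mathfrak l'$ of $E$ above such an $\ell$.}
\end{equation}
Let $\theta\in E$ be a root of $P$, and define the sign
\begin{equation}\label{eq:sign}
 \varepsilon_j=\prod_{\ell\in\Sigma'}\ \prod_{v\mid\ell}\eta_{j,v}(t_\ell-\theta).
\end{equation}

\begin{lemma}\label{lem:sign}
The choices in \textup{(b)} can be made so that the signs $\varepsilon_j$, for $j$ obstructed, take any prescribed values.
\end{lemma}

\begin{proof}
Let $j$ be obstructed and $q\mid D_j^\flat$. An inertia group of $q$ in $\Gal(M/\Q)$ is non-central of order two, and it lies in $\Gal(M/E)$ because $q\nmid2\Delta$. Its normalizer is $\Gal(M/E)$, so $q$ splits in $E$. The inertia groups at the two primes of $E$ above $q$ are the two non-central subgroups of order two of $\Gal(M/E)$, and $\eta_j$ is non-trivial on exactly one of them. Thus the factor at $q$ in~\eqref{eq:sign} is $\leg{t_q-\theta_1}q$ or $\leg{t_q-\theta_2}q$, where $\theta_1,\theta_2$ are the roots of $P$ modulo $q$.

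By~\eqref{eq:legendre} we may change $t_q$ so as to reverse both symbols. This preserves (b). It reverses $\varepsilon_{j'}$ for the obstructed $j'$ with $q\mid D_{j'}^\flat$, and leaves the other signs unchanged. The $D_{j'}^\flat$ are independent modulo squares, so these operations produce every vector of signs.
\end{proof}

These changes do not affect $A_1$ or $\fa_{1,j}$. For each obstructed $j$ we arrange that
\begin{equation}\label{eq:choice}
 \varepsilon_j\,\psi_j(\fa_{1,j}\fb_{1,j})\ne-1 .
\end{equation}

\subsection{Proof of Proposition~\ref{prop:class}.}
Let $Q$ be a product of high powers of the primes of $\Sigma'$, and let $t_0\equiv t_\ell\pmod{Q\Z_\ell}$ for $\ell\in\Sigma'$. We take the powers so high that, for $t\equiv t_0\pmod Q$ and $\ell\in\Sigma'$, each $F_i(t)/F_i(t_\ell)$ is the square of an $\ell$-adic unit. When $k=1$ we also require $(t-\theta)/(t_\ell-\theta)$ to be a square in $E\otimes\Q_\ell$.

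For large $t$ in this progression, $F_i(t)=A_iG_i(t)$ is positive and is a local norm from $K_j$ at every prime dividing $Q$. The product formula for the Hilbert symbols $(F_i(t),D_j)$ gives (i).

Under the hypothesis of (ii), each $G_i(t)$ is the norm of an integral ideal $\fg_i$ of $K_j$. Then $F_i(t)$ is a norm everywhere locally, so $F_i(t)=\N(\beta)$ for some $\beta\in K_j$, by Hasse's norm theorem. The ideal $\beta^{-1}\fa_{i,j}\fg_i\fb_{i,j}$ has norm one, so it has the form $\mathfrak c\bar{\mathfrak c}^{-1}$. As $\N(\beta)>0$, the class of $\fa_{i,j}\fg_i\fb_{i,j}$ lies in $\cC_j^2$.

We claim that it lies in $H_j^2$. We may assume that $j$ is obstructed. Let $\ell^e\,\|\,G_1(t)$ with $e\ge1$. Then $\ell$ splits in $E$, and $t-\theta$ has valuation $e$ at one prime $\mathfrak l'$ above $\ell$ and valuation $0$ at the other. If $\ell$ splits in $K_j$, the value of $\psi_j$ on the $\ell$-part of $\fg_1$ is $\eta_j(\mathfrak l')^e$, by~\eqref{eq:frob}. If $\ell$ is inert in $K_j$, then $e$ is even and both quantities equal $1$. Moreover $t-\theta$ is positive at the real places of $E$. The reciprocity law $\prod_v\eta_{j,v}(t-\theta)=1$ therefore gives
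\begin{equation}\label{eq:recip}
 \psi_j(\fg_1)=\prod_{v\mid Q}\eta_{j,v}(t-\theta)=\varepsilon_j .
\end{equation}
Now $\psi_j$ takes the values $\pm1$ on $\cC_j^2$, so~\eqref{eq:choice} proves the claim.

By (c) there is thus a prime ideal $\fl$ of $K_j$, above an auxiliary prime $\ell\mid A_i$, such that $\fl^2\fa_{i,j}\fg_i\fb_{i,j}$ is trivial in $\cC_j$. The ideal $\mathfrak m=\ell^{-1}\fl^2\fa_{i,j}\fg_i$ is integral of norm $F_i(t)$, and $\mathfrak m\fb_{i,j}$ has a generator of positive norm. This generator lies in $\fb_{i,j}$ and has norm $F_i(t)$. \qed

\begin{remark}\label{rem:example}
The sign in~\eqref{eq:recip} can be a true obstruction. The field $K=\Q(\sqrt{-14})$ has cyclic class group of order $4$, and $K(\sqrt2)/K$ is unramified. Let $\psi$ be a faithful class group character. Let $u\ge2$ be congruent to $2$ modulo a high power $14^n$. An ideal of norm $2u^2-1$ has the form $\mathfrak p\fg$, with $\mathfrak p^2=(7)$ and $\fg$ prime to $14$. The argument for~\eqref{eq:recip} shows that $\psi(\fg)$ has the same value as at $u=2$, namely $1$. But $\psi(\mathfrak p)=-1$. So $F_1(t)=2(14^nt+2)^2-1$ is not in $\N(\cO_K)$ for any $t\ge0$. Yet $K$ is admissible, since $7=\N\bigl((7+\sqrt{-14})/3\bigr)$.
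\end{remark}

\section{On unimodular matrices in a box.}\label{sec:box}

For $1\le S\le R$ and $T\ge1$ put
\[
 \cB(R,S,T)=\Bigl\{\mat{x}{x'}{y}{y'}\in SL_2(\Z):\ |x|\le R,\quad0<y\le S,\quad|y'|\le Ty\Bigr\}.
\]

\subsection{Distribution in residue classes.}
Estimates of the following kind are classical. We include a proof because we need uniformity in the shape of the box.

\begin{lemma}\label{lem:box}
For $m\ge1$ and $\gamma_0\in SL_2(\Z/m\Z)$ we have, with an absolute implied constant,
\[
 \#\{\gamma\in\cB(R,S,T):\gamma\equiv\gamma_0\bmod m\}=\frac{24}{\pi^2}\,\frac{RST}{|SL_2(\Z/m\Z)|}+O\bigl(mRS^{2/3}T\bigr).
\]
\end{lemma}

\begin{proof}
Let $x_0,x_0',y_0,y_0'$ be the entries of $\gamma_0$. Fix $y\equiv y_0\pmod m$. Write $y=y_1y_2$ with $y_1\mid m^\infty$ and $(y_2,m)=1$, and put $n=my$. We must count the pairs $(x,y')$ with $|x|\le R$, $|y'|\le Ty$ and
\begin{equation}\label{eq:cong}
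 x\equiv x_0,\quad y'\equiv y_0'\pmod m,\qquad xy'\equiv1+x_0'y\pmod n .
\end{equation}
Let $\mathcal K(u,v)$ be the sum of $e^{2\pi i(ux+vy')/n}$ over the solutions of~\eqref{eq:cong} modulo $n$.

Suppose that $x\equiv x_0\pmod m$ is prime to $y$. The second columns which complete $(x,y)$ in $SL_2(\Z)$ differ by the multiples of $(x,y)$, and modulo $m$ they run through the $m$ completions of $(x_0,y_0)$. So $x$ determines exactly one $y'$ modulo $n$, and $\mathcal K(0,0)=y_1\varphi(y_2)$.

By the Chinese remainder theorem, $\mathcal K(u,v)$ is the product of a sum modulo $my_1$ with $y_1$ terms and a Kloosterman sum modulo $y_2$. Weil's bound~\cite[Corollary 11.12]{IK} gives
\[
 |\mathcal K(u,v)|\le y_1\,\tau(y_2)\,y_2^{1/2}(u,v,y_2)^{1/2}\le\tau(y)\,(y_1y)^{1/2}(u,v,y)^{1/2},
\]
where $\tau$ is the divisor function.

We complete the sums over $x$ and $y'$ modulo $n$. The frequency $(0,0)$ contributes
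\[
 \frac{4RT}{m^2}\,\frac{\varphi(y_2)}{y_2}+O\Bigl(T+\frac Ry\Bigr).
\]
The exponential sum over an interval, at a frequency $0<|u|\le n/2$, is at most $n/|u|$. So the other frequencies contribute $O_\epsilon\bigl(n^\epsilon(y_1y)^{1/2}(T+R/y)\bigr)$. For $Y\ge1$ we have
\[
 \sum_{y\le Y}y_1^{1/2}\le Y\sum_{e\mid m^\infty}e^{-1/2}\ll_\epsilon m^\epsilon Y .
\]
Hence the errors sum over $y\le S$ to $O_\epsilon\bigl((mS)^{\epsilon}(S^{3/2}T+RS^{1/2})\bigr)$. This is acceptable because $S\le R$. Finally, M\"obius inversion gives
\[
 \sum_{\substack{y\le S\\ y\equiv y_0\ (m)}}\frac{\varphi(y_2)}{y_2}=\frac Sm\prod_{\ell\nmid m}(1-\ell^{-2})+O(\log2S),
\]
and $|SL_2(\Z/m\Z)|=m^3\prod_{\ell\mid m}(1-\ell^{-2})$.
\end{proof}

\subsection{Divisors as matrices.}
We write $[A,B,C]$ for the form $Ax^2+Bxy+Cy^2$. We fix a finite set of \emph{charts} $(\phi,\sigma)$, each made of an integral binary form $\phi$ and a matrix $\sigma=\mat1\kappa0h$.
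\begin{itemize}
\item If $k=1$, then $\phi$ runs through representatives of the $SL_2(\Z)$-classes of discriminant $\Delta$, primitive or not, and $\sigma$ is the identity.
\item If $k=2$, then $\phi=xy$, $h^2=\Delta$ and $0\le\kappa<|h|$.
\end{itemize}
Given a chart, define $d(\gamma)$ and $B(\gamma)$ by $\phi\circ(\gamma\sigma)=[d(\gamma),B(\gamma),*]$. These are polynomials with integer coefficients in the entries of $\gamma$. The first is the value of $\phi$ on the first column of $\gamma$, and
\begin{equation}\label{eq:shift}
 d\bigl(\gamma\mat1u01\bigr)=d(\gamma),\qquad B\bigl(\gamma\mat1u01\bigr)=B(\gamma)+2hu\,d(\gamma).
\end{equation}
For $\ell\notin\Sigma$, the form $\phi$ is non-degenerate modulo $\ell$ and has $\rho(\ell)$ zeros on $\mathbb P^1(\Fp_\ell)$.

\begin{lemma}\label{lem:param}
Let $w$ be large in terms of $\bF$. There are $O((\log X)^k)$ boxes $\cB(R,S,T)$, each with $S\ge w^{1/2}$ and $RST\ll X$, which have the following property. Let $X<t\le2X$ be an integer. Let $d=d_1\cdots d_k$, where $d_i\mid P_i(t)$ and $w\le d_i\le P_i(t)^{1/2}$, and where $(d_1,d_2)=1$ if $k=2$. Then
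\[
 d=d(\gamma),\qquad 2at+b=B(\gamma)
\]
for some chart and some $\gamma$ in one of the boxes.
\end{lemma}

\begin{proof}
In both cases $d\ll X$. We denote by $C$ a large constant depending on $\bF$, and by $x,x',y,y'$ the entries of $\gamma$.

Let $k=1$. The form $[d,\,2at+b,\,aP(t)/d]$ has discriminant $\Delta$, so it equals $\phi\circ\gamma$ for some chart and some $\gamma\in SL_2(\Z)$. We may assume that $|x|,|y|\ll d^{1/2}$. If $\Delta<0$ this is automatic. If $\Delta>0$, we multiply $\gamma$ on the left by an automorph of $\phi$, so that the two real linear factors of $\phi$ have comparable absolute values at $(x,y)$. Since $d$ is large we have $y\ne0$, and after changing the sign of $\gamma$ we have $y>0$. From $xy'-x'y=1$ we obtain
\[
 2d\,y'=B(\gamma)\,y+\frac{\partial\phi}{\partial x}(x,y),
\]
so $|y'|\ll(X/d)\,y$. Thus $\gamma\in\cB(CY^{1/2},CY^{1/2},CX/Y)$, where $Y$ is the power of $2$ with $Y/2<d\le Y$.

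Let $k=2$. Exchanging the indices if necessary, assume that $d_2\le d_1$. Write $P_i(t)=a_it+b_i=d_ie_i$. The matrix
\[
 \mu=\begin{pmatrix}d_1&a_1e_2\\ d_2&a_2e_1\end{pmatrix}
\]
has determinant $h=a_2b_1-a_1b_2$, with $h^2=\Delta$, and $(xy)\circ\mu=[d,\,2at+b,\,*]$. Its first column is primitive, so $\mu=\gamma\sigma$ for some chart and some $\gamma\in SL_2(\Z)$. Here $(x,y)=(d_1,d_2)$ and $hy'=a_2e_1-\kappa d_2$, so again $|y'|\ll(X/d)\,y$. Thus $\gamma\in\cB(R,S,CX/(RS))$, where $R$ and $S$ are the powers of $2$ with $R/2<d_1\le R$ and $S/2<d_2\le S$.
\end{proof}

\section{A mean square over divisors.}\label{sec:sieve}

\subsection{The sieve.}
We use the fundamental lemma of sieve theory~\cite[Lemma 6.3]{IK} in the following form.

\begin{lemma}\label{lem:fund}
There is an absolute constant $s\ge1$ with the following property. Consider a finite set with non-negative weights. Let $\Omega_\ell$ be subsets of it, indexed by a set $\mathcal P$ of primes $11\le\ell<w$. Suppose that for every squarefree product $m$ of primes of $\mathcal P$, the set $\bigcap_{\ell\mid m}\Omega_\ell$ has weight $Zg(m)+E_m$, where $Z\ge0$ and $g$ is multiplicative with $0\le g(\ell)\le5/\ell$. Then the weight of the complement of $\bigcup\Omega_\ell$ lies between
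\[
 \frac Z2\prod_{\ell\in\mathcal P}(1-g(\ell))-\sum_{m\le w^s}|E_m|
 \qquad\text{and}\qquad
 2Z\prod_{\ell\in\mathcal P}(1-g(\ell))+\sum_{m\le w^s}|E_m|.
\]
\end{lemma}

Fix a coherent family $K_1,\dots,K_r$, and let $Q$, $t_0$, $G_i$ and $G$ be as in Proposition~\ref{prop:class}. Put
\[
 w=X^{1/(4s)},\qquad V(y)=\prod_{\ell<y,\ \ell\nmid Q}\Bigl(1-\frac{1+\rho(\ell)}\ell\Bigr),\qquad\cM=\frac XQ\,V(w).
\]
By~\eqref{eq:mertens},
\begin{equation}\label{eq:M}
 \cM\gg_Q X(\log X)^{-k-1}.
\end{equation}
Let $\cA$ be the set of primes $X<p\le2X$ with $p\equiv t_0\pmod Q$ such that $G(p)$ has no prime factor below $w$. We stress that the implied constants in Lemma~\ref{lem:lower} and Proposition~\ref{prop:ms} depend neither on $Q$ nor on $r$.

\begin{lemma}\label{lem:lower}
We have $|\cA|\gg\cM$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:fund} to the primes $p\equiv t_0\pmod Q$ in $(X,2X]$, with $\Omega_\ell=\{p:\ell\mid P(p)\}$ for $\ell<w$, $\ell\nmid Q$. We take $Z=\varphi(Q)^{-1}\int_X^{2X}du/\log u$ and $g(\ell)=\rho(\ell)/(\ell-1)$. Each $m\le X^{1/4}$ involves at most $\tau(m)$ reduced classes modulo $Qm$. The Bombieri--Vinogradov theorem~\cite[Theorem 17.1]{IK} and Cauchy's inequality therefore give $\sum_m|E_m|\ll_QX(\log X)^{-4}$. It remains to note that
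\[
 \prod_{\ell<w,\ \ell\nmid Q}(1-g(\ell))=V(w)\prod_{\ell<w,\ \ell\nmid Q}\Bigl(1-\frac1\ell\Bigr)^{-1}\gg V(w)\,\frac{\varphi(Q)}Q\log X.\qedhere
\]
\end{proof}

For $p\in\cA$, let $\cD(p)$ be the set of integers $d=d_1\cdots d_k>1$ with $d_i\mid G_i(p)$ and $d_i\le G_i(p)^{1/2}$. The factors $d_i$ are determined by $d$, and each is either $1$ or at least $w$. Recall that $\Xi=\chi_1+\dots+\chi_r$.

\begin{proposition}\label{prop:ms}
We have
\[
 \sum_{p\in\cA}\ \sum_{d\in\cD(p)}\Xi(d)^2\ll r\,\cM .
\]
\end{proposition}

We split the sum according to whether some $d_i$ equals $1$.

\subsection{Terms in which some $d_i$ equals $1$.}
These occur only when $k=2$. Then $d$ divides one of the two linear values $P_i(p)$, we have $d\ll X^{1/2}$, and the prime factors of $d$ lie in $[w,X]$.

Given $i$ and $d$, the prime $p$ lies in a single class modulo $Qd$. We sift the integers $t\in(X,2X]$ of this class by the conditions $\ell\mid tP(t)$, for $\ell<w$ and $\ell\nmid Q$. Here $Z=X/(Qd)$, $g(\ell)=(1+\rho(\ell))/\ell$ and $\sum_m|E_m|\ll X^{1/3}$. So there are $O(\cM/d)$ possibilities for $p$.

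By positivity we may extend the sum to all $d>1$ composed of primes in $[w,X]$. These terms thus contribute
\[
 \ll\cM\sum_d\frac{\Xi(d)^2}d=\cM\sum_{j,j'}\biggl(\ \prod_{w\le\ell\le X}\Bigl(1-\frac{\chi_j\chi_{j'}(\ell)}\ell\Bigr)^{-1}-1\biggr).
\]
As $X\to\infty$ the product tends to $4s$ if $j=j'$, and to $1$ otherwise. The contribution is therefore $O(r\cM)$.

\subsection{A local average.}
To treat the other terms, fix a chart and define a function on $SL_2(\Z/Q\Z)$ by
\[
 W(\gamma)=\begin{cases}\Xi(d(\gamma))^2&\text{if $(d(\gamma),Q)=1$ and $B(\gamma)\equiv2at_0+b\pmod Q$,}\\0&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:mean}
The mean value $\overline W$ of $W$ satisfies
\[
 \overline W\le\frac{2|h|\,r}Q\prod_{\ell\mid Q,\ \ell\notin\Sigma}\Bigl(1-\frac{\rho(\ell)}{\ell+1}\Bigr).
\]
\end{lemma}

\begin{proof}
Expand $\Xi^2=\sum_{j,j'}\chi_j\chi_{j'}$. The mean of each term is a product of local means over $SL_2(\Z/\ell^e\Z)$, for $\ell^e\,\|\,Q$. In each of these we first average over $u$ in~\eqref{eq:shift}. If $d(\gamma)$ is a unit, the congruence on $B$ holds for a proportion at most $(2h,\ell^e)\ell^{-e}$ of the $u$. For $\ell\notin\Sigma$ the proportion is exactly $\ell^{-e}$.

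Let $j\ne j'$. Some prime $\ell\notin\Sigma$ divides exactly one of $D_j$ and $D_{j'}$. The local mean at this prime is $\ell^{-e}$ times the mean of $\leg{\phi(x,y)}\ell$ over the non-zero vectors of $\Fp_\ell^2$. This vanishes, because a non-degenerate binary form takes all non-zero values equally often.

For $j=j'$ it suffices to note that, when $\ell\notin\Sigma$, the proportion of $\gamma$ for which $d(\gamma)$ is a unit is $1-\rho(\ell)/(\ell+1)$.
\end{proof}

\subsection{Terms in which every $d_i$ is at least $w$.}
For $\ell\nmid Q$ and $\gamma\in SL_2(\Fp_\ell)$ put $t(\gamma)=(B(\gamma)-b)/(2a)\in\Fp_\ell$. Let $\Omega_\ell$ be the set of matrices satisfying
\[
 d(\gamma)\,t(\gamma)\,P(t(\gamma))=0\quad\text{in }\Fp_\ell,
\]
and let $g(\ell)$ be its density in $SL_2(\Fp_\ell)$. By~\eqref{eq:shift}, $t(\gamma)$ is uniformly distributed on the set where $d(\gamma)\ne0$. Hence
\begin{equation}\label{eq:g}
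 1-g(\ell)=\Bigl(1-\frac{\rho(\ell)}{\ell+1}\Bigr)\Bigl(1-\frac{1+\rho(\ell)}\ell\Bigr),
\end{equation}
and in particular $g(\ell)\le5/\ell$.

Lemma~\ref{lem:param} attaches to each pair $(p,d)$ under consideration a chart, a box $\cB(R,S,T)$ and a matrix $\gamma$ in that box. The chart and the matrix determine $(p,d)$. Moreover $W(\gamma)=\Xi(d)^2$, and $\gamma\notin\Omega_\ell$ for all $\ell<w$ with $\ell\nmid Q$.

Fix the chart and the box. We give the matrices of the box the weights $W(\gamma)$, and sift them by the primes $\ell\nmid Q$ below $w_1=w^{1/(40s)}$. Summing Lemma~\ref{lem:box} over at most $(Qm)^3$ classes modulo $Qm$, we see that the hypothesis of Lemma~\ref{lem:fund} holds with
\[
 Z=\frac{24}{\pi^2}RST\,\overline W\ll X\overline W,\qquad E_m\ll r^2(Qm)^4\,XS^{-1/3}\ll_{Q,r}m^4Xw^{-1/6}.
\]
The sum of $|E_m|$ over $m\le w_1^s=w^{1/40}$ is $O_{Q,r}(Xw^{-1/24})$, which is negligible by~\eqref{eq:M}. By Lemma~\ref{lem:mean} and~\eqref{eq:g}, the main term is
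\[
 \ll\frac{rX}Q\,V(w_1)\prod_{\ell<w_1,\ \ell\notin\Sigma}\Bigl(1-\frac{\rho(\ell)}{\ell+1}\Bigr).
\]
The last product no longer depends on $Q$. By~\eqref{eq:mertens} it is $O((\log X)^{-k})$, and also $V(w_1)\ll V(w)$. Each chart and box therefore contributes $O(r\cM(\log X)^{-k})$. There are $O(1)$ charts and $O((\log X)^k)$ boxes, so the total is $O(r\cM)$. This completes the proof of Proposition~\ref{prop:ms}. \qed

\section{Proof of Theorem~\ref{th:main}.}\label{sec:proof}

We prove a more precise statement, which holds for every large $X$.

\begin{theorem}\label{th:precise}
For every quadratic system $\bF$ there is an integer $C(\bF)$ with the following property. Let $\mathcal F$ be a set of $C(\bF)$ admissible quadratic fields, and choose fractional ideals $\fb_1,\dots,\fb_k$ of norm one in each of them. Then there is $c_0>0$ such that, for all large $X$,
\[
 \max_{K\in\mathcal F}\ \pi_{K,\fb}(X)\ge c_0\frac X{(\log X)^{k+1}} .
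\]
\end{theorem}

It follows that fewer than $C(\bF)$ admissible fields possess ideals for which~\eqref{eq:limsup} fails. This is Theorem~\ref{th:main}.

\subsection{Reduction to a coherent family.}
Let $r$ be an integer, to be chosen in terms of $\bF$ alone, and put $C(\bF)=2^{r+1}4^{|\Sigma|}$. There are eight quadratic \'etale algebras over $\Q_2$, and four over $\Q_\ell$ for odd $\ell$. So $\mathcal F$ contains $2^r$ fields which are isomorphic to one another at each prime of $\Sigma$.

The integers $D^\flat$ attached to these fields are distinct. Indeed, if two of them, with discriminants $D$ and $D'$, had the same $D^\flat$, then $\Q(\sqrt{DD'})$ would be a quadratic field unramified at every prime. These $2^r$ squarefree integers therefore span a subspace of $\Q^\times/\Q^{\times2}$ of dimension at least $r$. Thus $\mathcal F$ contains a coherent family $K_1,\dots,K_r$, to which we apply \S\ref{sec:class} and \S\ref{sec:sieve}.

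\subsection{End of the proof.}
Let $p\in\cA$. The number of integral ideals of $K_j$ of norm $G(p)$ is
\[
 n_j(p)=\prod_{i=1}^k\ \sum_{d_i\mid G_i(p)}\chi_j(d_i).
\]
By Proposition~\ref{prop:class}(i), $\chi_j$ takes the same value at $d_i$ and at $G_i(p)/d_i$. We pair these divisors and sum over $j$. Since $G_i(p)>1$, we obtain
\begin{equation}\label{eq:key}
 \sum_{j=1}^rn_j(p)\ge2^k\Bigl(r-\sum_{d\in\cD(p)}|\Xi(d)|\Bigr).
\end{equation}

Let $\cA_0$ be the set of $p\in\cA$ with $n_j(p)=0$ for every $j$. We have $G(p)\le X^3=w^{12s}$, so $G(p)$ has at most $12s$ prime factors and $|\cD(p)|\le2^{12s}$. For $p\in\cA_0$, inequality~\eqref{eq:key} and Cauchy's inequality give
\[
 r^2\le2^{12s}\sum_{d\in\cD(p)}\Xi(d)^2 .
\]
We sum over $p\in\cA_0$, and use Proposition~\ref{prop:ms} and Lemma~\ref{lem:lower}. For large $X$ this yields
\[
 |\cA_0|\le\frac{C_1}{r}\,|\cA|,
\]
where $C_1$ depends only on $\bF$. We choose $r\ge2C_1$.

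Then at least half of the primes of $\cA$ have $n_j(p)>0$ for some $j$. One value of $j$ serves for at least $|\cA|/(2r)$ of them. By Proposition~\ref{prop:class}(ii), the equations~\eqref{eq:main} are soluble in $K_j$ for each of these primes. Lemma~\ref{lem:lower} and~\eqref{eq:M} now give
\[
 \pi_{K_j,\fb}(2X)\ge\frac{|\cA|}{2r}\gg_Q\frac X{(\log X)^{k+1}} .
\]
This proves Theorem~\ref{th:precise}, and with it Theorem~\ref{th:main}. \qed

\end{document}
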